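\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sl}{\mathbb{S}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\inn}{\text{ in }}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\newcommand{\Npiv}{N_{\mathrm{piv}}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Random walk near the percolation threshold]{Random walk near the percolation threshold in every dimension: a quasi-polynomial bound on the correlation length}
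\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical and near-critical bond percolation on $\Z^d$, and random walk on its clusters, for every $d\ge3$ and without the triangle condition. We prove that the correlation length at $p_c\pm\eps$ is at most $\exp(C\log^2(1/\eps))$. The best earlier bound valid in all dimensions was $\exp(C\eps^{-2})$, and a power of $1/\eps$ is expected. We also show that the diffusivity of random walk on the infinite cluster at $p_c+\eps$ is at least $\exp(-C\log^2(1/\eps))$. At $p_c$ itself, the mean effective resistance between two connected points in a box of radius $r$ exceeds $\exp(c\sqrt{\log r})$ for infinitely many $r$. The main new observation is that a cluster with few pivotal edges has a small sumset with an independent copy of itself, and must therefore be nearly space-filling.
\end{abstract}
\maketitle

\section{Introduction and main results}

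We study random walk on percolation clusters of $\Z^d$ when the parameter is at or close to the critical value $p_c$. De Gennes \cite{dG} proposed this model to describe transport in a medium that is barely connected. One wants to know how large the electrical resistance of a critical cluster is, and how quickly the walk on the infinite cluster slows down as $p\downarrow p_c$. Both questions are tied to the rate at which the correlation length diverges.

In high dimensions the answers are known. Kozma and Nachmias \cite{KN} proved the Alexander--Orbach conjecture for the incipient infinite cluster (IIC). Heydenreich, van der Hofstad and Hulshof \cite{HHH} extended this to models that satisfy the strong triangle condition, and they estimated exit times from Euclidean balls. Their lower bounds on the resistance across such balls come from counting pivotal edges, and mean-field estimates are what supply these edges. The scaling limit of the walk \cite{BRH,CCF} and the order of the near-critical diffusivity \cite{GHL} have since been found. The planar case is also well developed \cite{Kes,DMMY}.

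For the nearest-neighbor lattice, none of this applies when $3\le d\le 10$. Here we show that pivotal edges are plentiful in every dimension, for a reason that has nothing to do with mean-field behavior.

\subsubsection*{Our contribution}
For every $d\ge3$ we prove the following.
\begin{enumerate}
\item The correlation length is at most quasi-polynomial in $1/|p-p_c|$, on both sides of $p_c$. The same bound holds for the thickness of the thinnest percolating slab.
\item The conductivity of the infinite cluster, and the diffusivity of the walk on it, vanish at most quasi-polynomially fast as $p\downarrow p_c$.
\item At $p_c$, the mean number of pivotal edges grows faster than any power of the logarithm of the distance, along a sequence of scales. So does the mean resistance.
\end{enumerate}

\subsection{Percolation and random walk}

\subsubsection*{Percolation}
Fix $d\ge3$. Under $\P_p$, each nearest-neighbor edge of $\Z^d$ is open with probability $p$, independently of the others. We write $\Ccal(x)$ for the vertex set of the cluster of $x$, and $\theta(p)=\P_p(|\Ccal(0)|=\infty)$. The event $\{x\conn y\inn A\}$ requires an open path with all its vertices in $A$. Distances are taken in the supremum norm. We set
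\[
Q_r=[-r,r]^d\cap\Z^d,\qquad Q_r(x)=x+Q_r,\qquad \partial Q_r=\{x:\|x\|_\infty=r\},
\]
and $\Sl_M=\Z^2\times([-M,M]\cap\Z)^{d-2}$. Let $K_r=\{x:0\conn x\inn Q_r\}$ be the restricted cluster of the origin, and put
\[
\chi_r(p)=\E_p|K_r|,\qquad \pi_r(p)=\P_p(0\conn\partial Q_r).
\]

\subsubsection*{Random walk above $p_c$}
For $p>p_c$, let $X$ be the walk on the infinite cluster that crosses each open edge at rate one. For almost every configuration, $N^{-1/2}X_{Nt}$ converges to $\sigma(p)$ times a standard Brownian motion \cite{BB,MP}. The \emph{diffusivity} $\sigma^2(p)$ satisfies the Einstein relation $\sigma^2(p)=2\mathsf a(p)/\theta(p)$, where
\begin{equation}\label{e:cond}
\mathsf a(p)=\lim_{N\to\infty}\frac1{|Q_N|}\,\E_p\min_{v}\sum_{\{x,y\}\subseteq Q_N\text{ open}}\big(v(x)-v(y)\big)^2
\end{equation}
is the \emph{conductivity}. The minimum is over functions with $v(x)=x_1$ on $\partial Q_N$. See \cite[Section 1.3]{GHL} for these facts.

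\subsubsection*{Large critical clusters}
In \cite{HHH} the IIC is constructed by weighting a configuration by the number of vertices connected to the origin. We use the finite-volume version of this scheme. Let $\Q_r$ be the law of a pair $(\omega,x)$ given by
\[
\Q_r(F\times\{x\})=\P_{p_c}\big(F\cap\{0\conn x\inn Q_r\}\big)/\chi_r(p_c).
\]
Let $\Npiv(0,x)$ be the number of open pivotal edges for $\{0\conn x\inn Q_r\}$. Let $\Reff(0,x)$ be the effective resistance between $0$ and $x$ in the open subgraph of $Q_r$.

\subsection{Main results}

Our first theorem concerns the geometry of near-critical clusters.

\begin{theorem}[The correlation length is quasi-polynomial]\label{th:length}
For each $d\ge3$ there are $C,\eps_0>0$ such that the following hold for $0<\eps\le\eps_0$, with
\[
\ell=\exp\big(C\log^2(1/\eps)\big).
\]
\begin{enumerate}
\item[(a)] If $p=p_c-\eps$, then $\pi_r(p)\le2e^{-r/\ell}$ for all $r\ge1$, and $\E_p|\Ccal(0)|\le\ell$.
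\item[(b)] If $p=p_c+\eps$, then $\P_p(0\conn\infty\inn\Sl_\ell)\ge1/\ell$.
\item[(c)] If $p=p_c+\eps$, then $\P_p(0\conn\partial Q_r,\ |\Ccal(0)|<\infty)\le4d\,e^{-r/\ell}$ for all $r\ge1$.
\end{enumerate}
\end{theorem}

Part (b) says that $p_c(\Sl_M)\le p_c+\exp(-c\sqrt{\log M})$ for large $M$. The next two theorems concern the walk.

\begin{theorem}[Random walk on the slightly supercritical cluster]\label{th:walk}
For each $d\ge3$ there are $C,\eps_0>0$ such that, for $0<\eps\le\eps_0$,
\[
\sigma^2(p_c+\eps)\ \ge\ \mathsf a(p_c+\eps)\ \ge\ \exp\big(-C\log^2(1/\eps)\big).
\]
\end{theorem}

By the invariance principle, the exit time of the walk from $Q_r$ is therefore at most of order $r^2\exp(C\log^2(1/\eps))$ as $r\to\infty$.

\begin{theorem}[Resistance of critical clusters]\label{th:crit}
For each $d\ge3$ there is $c>0$ such that, for all large $N$,
\[
\max_{r\le N}\E_{\Q_r}[\Reff(0,x)]\ \ge\ \max_{r\le N}\E_{\Q_r}[\Npiv(0,x)]\ \ge\ \exp\big(c\sqrt{\log N}\big).
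\]
\end{theorem}

By the commute time identity, the same lower bound holds for the commute time of simple random walk between $0$ and $x$ in $K_r$, divided by the sum of the degrees in $K_r$.

\subsection{Discussion}

\subsubsection*{Literature}
Grimmett and Marstrand \cite{GM} proved that $p_c(\Sl_M)\to p_c$. A new approach to their theory is given in \cite{DERST}. Duminil-Copin, Kozma and Tassion \cite{DKT} made the theorem quantitative. They bounded the correlation length by $\exp(C\eps^{-2})$, and $p_c(\Sl_M)-p_c$ by $C/\sqrt{\log M}$. This is the closest earlier work, and \cite[Section 1.2]{GHL} records it as the best bound known in general dimension.

Kozma and Nitzan \cite{KNi} conjectured a gluing inequality, stated as Theorem \ref{th:glue} below, and showed that it implies $\theta(p_c)=0$. The absence of critical percolation on $\Z^3$ was proved in \cite{OAI} by means of a connection inequality of this kind. We credit the inequality, and the strategy of the proof in Appendix \ref{app}, to that line of work, and we claim no novelty for either.

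Several other steps adapt known arguments. The renormalization in Section \ref{sec:renorm}, including its stopping rule, is the Kozma--Nitzan form of the Grimmett--Marstrand construction. Lemma \ref{lem:layer} adapts the layering argument of \cite{CCN}. Lemma \ref{lem:moment} is a second-moment form of an inequality of Aizenman and Barsky \cite{AB}. Lemma \ref{lem:pair} goes back to Cerf \cite{Cerf}, and we use the form given in \cite{CMT}. The passage from disjoint crossings to conductivity is classical \cite{CC}.

\subsubsection*{What is not proved}
The conjectured bounds are power laws, and we do not reach them: that would require replacing $\log^2(1/\eps)$ by $\log(1/\eps)$. Theorem \ref{th:crit} concerns means in finite volume. It does not determine the spectral dimension of the IIC in low dimensions.

\subsubsection*{Overview of the proofs}
All three theorems follow from one criterion, Theorem \ref{th:main}. Suppose that up to scale $R$ connections have at most $\Lambda$ pivotal edges on average, and that the one-arm probability is at least a small negative power of $\Lambda$. The criterion says that if $\log R$ is of order $\log^2\Lambda$, then a slab percolates.

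In Section \ref{sec:vol} we show that few pivotal edges force the sumset of two independent clusters to be small. The Pl\"unnecke--Ruzsa inequality then shows that clusters fill a fraction $\Lambda^{-C}$ of space. In Section \ref{sec:two} we deduce that two distinct large clusters rarely come close. Both estimates lose only a power of $\Lambda$, whatever the scale.

The range of scales $[1,R]$ splits into about $\log R/\log\Lambda$ windows of ratio $\Lambda^C$. Across one of them the one-arm probability hardly drops, and this is where the square of the logarithm enters. In Section \ref{sec:steer} we use that window to steer any long connection in any direction with high probability. Section \ref{sec:renorm} turns steering into percolation, and Section \ref{sec:end} deduces the main results.

\section{Definitions, important results and the main theorem}

Constants $c,C$ depend only on $d$ and may change from line to line. Numbered constants are fixed positive integers that depend only on $d$. We often drop $p$ from the notation, and a prime on $\chi_r$ or $\pi_r$ denotes the derivative in $p$. By Russo's formula,
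\begin{equation}\label{e:russo}
(1-p)\chi_r'=\sum_{y\in Q_r}\E\big[\#\{\text{closed pivotal edges for }0\conn y\inn Q_r\}\big].
\end{equation}
Likewise, $p\chi_r'$ is the same sum with open pivotal edges.

\begin{defn}[Few pivotal edges]
For an integer $n\ge1$, write
\[
\Lambda=2^n,\qquad R=\Lambda^n=2^{n^2}.
\]
For $\kappa\in(0,\frac12]$, we say that $p\in(0,1)$ satisfies $\mathsf H(n,\kappa)$ if
\[
\pi_R(p)\ge\Lambda^{-\kappa}\qquad\text{and}\qquad\chi_r'(p)\le\Lambda\chi_r(p)\quad\text{for }r=1,2,4,\dots,R.
\]
\end{defn}

\begin{defn}[Networks]
A \emph{network} is a finite subgraph of $\Z^d$ whose edges are open independently, each with its own probability in $[0,1]$. A box is \emph{fresh} if the network contains all of its vertices and edges, and each of these edges is open with probability $p$.
\end{defn}

A \emph{crossing} of $Q_N$ is an open path in $Q_N$ from $\{x_1=-N\}$ to $\{x_1=N\}$. Our main technical result is the following.

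\begin{theorem}[Few pivotal edges force percolation]\label{th:main}
For each $d\ge3$ there are $\kappa\in(0,\frac12]$, $C$ and $n_0$ with the following property. If $n\ge n_0$ and $p$ satisfies $\mathsf H(n,\kappa)$, then there is an integer $M\le CR$ such that
\begin{enumerate}
\item[(a)] $\P_p(Q_M\conn\infty\inn\Sl_M)\ge\frac12$;
\item[(b)] $\P_p(Q_N\text{ has no crossing})\le\exp(-m^{d-1})$ for all $N\ge M$, where $m=\lfloor\frac{2N+1}{2M+1}\rfloor$.
\end{enumerate}
\end{theorem}

Besides the Harris and BK inequalities \cite{Gri}, we rely on three known results. The first is proved in Appendix \ref{app}, to keep the paper self-contained.

\begin{theorem}[Gluing inequality]\label{th:glue}
Consider a finite graph whose edges are open independently, with arbitrary probabilities. For all vertex sets $o$, $A\neq\emptyset$ and $T$,
\[
\P(o\conn A,\ o\nconn T)\le\max_{a\in A}\P(a\nconn T).
\]
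\end{theorem}

For a finite set $S\ni0$, let $\varphi_p(S)=p\sum\P_p(0\conn x\inn S)$, where the sum is over the edges $\{x,y\}$ with $x\in S$ and $y\notin S$.

\begin{theorem}[Duminil-Copin and Tassion \cite{DCT}]\label{th:dct}
We have $\varphi_{p_c}(S)\ge1$ for every finite $S\ni0$. If $0\in S\subseteq Q_r$, then $\pi_{k(r+1)}(p)\le\varphi_p(S)^k$ for all $k\ge1$. Moreover,
\[
\pi_r'(p)\ge\frac{1-\pi_r(p)}{p(1-p)}\min_{0\in S\subseteq Q_r}\varphi_p(S).
\]
\end{theorem}

For finite $A,B\subseteq\Z^d$, write $A+B=\{a+b:a\in A,\ b\in B\}$, and write $kB$ for the $k$-fold sumset $B+\dots+B$.

\begin{theorem}[Pl\"unnecke--Ruzsa inequality, see \cite{Pet}]\label{th:PR}
If $A\ne\emptyset$ and $|A+B|\le L|A|$, then $|kB|\le L^k|A|$ for all $k\ge1$.
\end{theorem}

\section{The layer lemma}

A cluster that crosses many layers has a chance in each of them to meet a target. The gluing inequality lets us estimate that chance from the middle of the layer, where there is room on all sides.

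\begin{lemma}[Layer lemma]\label{lem:layer}
Consider a network and a random set $T$ of its vertices. Suppose that the events $\{x\in T\}$ are independent of each other and of the edges. Let $g$ be an integer-valued function on the vertices that changes by at most $1$ along each edge, let $o\subseteq\{g\le0\}$, and let $w,J\ge1$ be integers. Suppose that
\[
\P\big(a\conn T\inn\{3w(j-1)<g\le3wj\}\big)\ge\beta
\]
whenever $1\le j\le J$ and $g(a)=3wj-w$. Then
\[
\P\big(o\conn\{g\ge3wJ\},\ o\nconn T\big)\le(1-\beta)^J.
\]
\end{lemma}

\begin{proof}
Let $V_j=\{g\le3wj\}$. Let $N_j$ be the event that, inside $V_j$, the set $o$ is connected to $\{g=3wj\}$ but not to $T$. The event in the lemma implies $N_J$, and $N_j\subseteq N_{j-1}$ for $j\ge2$.

Condition on the edges inside $V_{j-1}$ and on $T\cap V_{j-1}$. This determines $N_{j-1}$. Join each $x\in V_j$ to one new vertex by an edge that is open when $x\in T$. On $N_j$, the set $o$ is connected to $A=\{g=3wj-w\}$ but not to the new vertex. Each $a\in A$ is connected to the new vertex with conditional probability at least $\beta$. By Theorem \ref{th:glue}, $N_j$ has conditional probability at most $1-\beta$, and induction on $j$ completes the proof.
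\end{proof}

\section{Lower bounds on the volume}\label{sec:vol}

The main result of this section says that clusters with few pivotal edges are nearly space-filling.

\begin{prop}[Volume lower bound]\label{prop:vol}
There is $C_1$ such that, for large $n$, condition $\mathsf H(n,\frac12)$ implies
\[
\chi_r\ge\Lambda^{-C_1}r^d\qquad\text{for all }1\le r\le R.
\]
\end{prop}

We need three lemmas. The first two hold for every $p\in(0,1)$ and $r\ge1$.

\begin{lemma}[Pivotal edges control a sumset]\label{lem:sumset}
If $\tilde K_r$ is an independent copy of $K_r$, then
\[
\E|K_r+\tilde K_r|\le\chi_{4r}+\chi_{4r}'.
\]
\end{lemma}

\begin{proof}
Condition on $K_{4r}$ and on all edges of $Q_{4r}$ that touch it. This determines $K_r$, and the edges inside $Q_{4r}\setminus K_{4r}$ keep their law. For $y\in Q_{2r}\setminus K_{4r}$, let $E_y$ be the event that $y$ is connected in $Q_{4r}\setminus K_{4r}$ to a neighbor of $K_{4r}$. On $E_y$ there is a closed pivotal edge for $\{0\conn y\inn Q_{4r}\}$.

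The conditional probability of $E_y$ is at least the probability that $y\conn K_{4r}$ in $Q_{4r}$ in an independent configuration, as we see by stopping a path just before it enters $K_{4r}$. The cluster of $y$ in $Q_r(y)$ in that configuration has the law of $y-\tilde K_r$. This set meets $K_r$ exactly when $y\in K_r+\tilde K_r$.

So $E_y$ has conditional probability at least that of $\{y\in K_r+\tilde K_r\}$. Sum over $y\in Q_{2r}\setminus K_{4r}$, add $|K_{4r}|$ for the remaining vertices, and apply \eqref{e:russo}.
\end{proof}

\begin{lemma}[Second moment of the volume]\label{lem:moment}
$\E|K_r|^2\le\chi_r^2+\chi_{2r}\chi_r'$.
\end{lemma}

\begin{proof}
All connections in this proof are in $Q_r$. Let $x,y\in K_r$. If no single open edge separates $0$ from both $x$ and $y$, then $\{0\conn x\}$ and $\{0\conn y\}$ occur disjointly, by Menger's theorem. By the BK inequality, such pairs contribute at most $\chi_r^2$.

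Otherwise let $e=(u,v)$ be the last such edge, and let $C^e$ be the cluster of $0$ when $e$ is closed. Then $u\in C^e$ and $v\notin C^e$. By Menger's theorem again, $\{v\conn x\}$ and $\{v\conn y\}$ occur disjointly off $C^e$. Conditioning on $C^e$ and applying the BK inequality bounds the probability of this by
\[
\P(e\text{ is open and pivotal for }0\conn x,\ u\in C^e)\;\P(v\conn y).
\]
The sum of the last factor over $y$ is at most $\chi_{2r}$. The sum of the first factor over oriented edges $e$ and over $x$ is $p\chi_r'$.
\end{proof}

\begin{lemma}[Sums of paths]\label{lem:paths}
Let $\Gamma\subseteq\Z^d$ be finite and connected. Suppose that for each $i$ it contains two points that differ by $2re_i$. Then $|d\Gamma|\ge(2r/d)^d$.
\end{lemma}

\begin{proof}
Let $\gamma_i:[0,1]\to\mathbb R^d$ follow a lattice path in $\Gamma$, with $\gamma_i(1)-\gamma_i(0)=2re_i$. The map $(t_1,\dots,t_d)\mapsto\sum_i\gamma_i(t_i)$ induces a continuous map from $\mathbb R^d/\Z^d$ to $\mathbb R^d/2r\Z^d$. The induced map is homotopic to the homeomorphism $t\mapsto2rt$, so it is onto. Hence the set of sums $\sum_i\gamma_i(t_i)$ has Lebesgue measure at least $(2r)^d$. Each such sum lies within distance $d/2$ of $d\Gamma$.
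\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vol}]
The claim is trivial for $r<\Lambda^3$ once $C_1\ge3d$. Otherwise let $2^m\le r<2^{m+1}$, and consider the radii $\rho=2^m8^{-j}$ for $1\le j\le n$. The product of the $n$ ratios $\chi_{8\rho}/\chi_\rho$ is at most $|Q_R|\le\Lambda^{2dn}$. So one of these radii satisfies $\chi_{8\rho}\le\Lambda^{2d}\chi_\rho$. Fix it, and note that $\rho\ge r/(2\Lambda^3)$.

Write $K=K_\rho$, $\chi=\chi_\rho$ and $L=2\Lambda^{2d+1}$. Lemmas \ref{lem:sumset} and \ref{lem:moment} give
\[
\E|K+\tilde K|\le L\chi,\qquad\E|K|^2\le L\chi^2.
\]
By the Paley--Zygmund inequality, $\P(|K|\ge\chi/2)\ge1/(4L)$. So there is a deterministic set $A$, a possible value of $K$, such that
\[
\chi/2\le|A|\le\E|A+\tilde K|\le4L^2\chi.
\]

Let $\mathfrak S$ be the group of signed permutations of the coordinates. It preserves the law of $\tilde K$. Since $\tilde K$ meets $\partial Q_\rho$ with probability at least $1/\Lambda$, there is a connected set $B\ni0$ that meets $\partial Q_\rho$ and satisfies
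\[
\sum_{\mathfrak s\in\mathfrak S}|A+\mathfrak sB|\le4|\mathfrak S|L^2\Lambda\chi\le L_1|A|,\qquad L_1=8|\mathfrak S|L^2\Lambda.
\]
The set $\Gamma=\bigcup_{\mathfrak s}\mathfrak sB$ is connected, and $|A+\Gamma|\le L_1|A|$. For each $i$ it contains a point $v$ with $v_i=\rho$, together with the reflected point $v-2\rho e_i$. Lemma \ref{lem:paths} and Theorem \ref{th:PR} now give
\[
(2\rho/d)^d\le|d\Gamma|\le L_1^d|A|\le4L^2L_1^d\,\chi.
\]
Since $\chi_r\ge\chi$, and $L$, $L_1$ and $r/\rho$ are at most fixed powers of $\Lambda$, the proposition follows.
\end{proof}

From now until the end of Section \ref{sec:steer} we assume that $n$ is large and that $\mathsf H(n,\frac12)$ holds. We set
\[
t=\Lambda^{-C_1-1},\qquad J=\Lambda^{C_1+2},\qquad h_w=(3w)^{-d}.
\]
Proposition \ref{prop:vol} has two consequences for $1\le w\le R$. First, $\chi_w\ge2t|Q_w|$, so
\begin{equation}\label{e:level}
A_w=\{x:\P(x\in K_w)\ge t\}\quad\text{satisfies}\quad|A_w|\ge t|Q_w|.
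\end{equation}
Second, mark each vertex independently with probability $h_w$. Since $h_w|K_w|\le1$,
\begin{equation}\label{e:mark}
\P(K_w\text{ contains a mark})\ge\tfrac12h_w\chi_w\ge t.
\end{equation}
With these marks as the target we may therefore take $\beta=t$ in Lemma \ref{lem:layer}, provided that the boxes $Q_w(a)$ are fresh. The resulting bound is $(1-t)^J\le e^{-\Lambda}$.

\section{Upper bounds on two-arm probabilities}\label{sec:two}

For $y,y'\in Q_r$, let $\mathsf{Two}_r(y,y')$ be the event that $y$ and $y'$ lie in distinct clusters of the open subgraph of $Q_r$, both of which meet $\partial Q_r$. Put $\alpha_r=\P(\mathsf{Two}_r(0,e_1))$.

\begin{lemma}[Two arms from an edge]\label{lem:edge}
There is $C_2$ such that $\alpha_r\le\Lambda^{C_2}r^{-d}$ for $r=1,2,4,\dots,R$.
\end{lemma}

\begin{proof}
The claim is trivial for $r<16J$ if $C_2$ is large. Otherwise put $w=r/(16J)$. For $v\in\{0,e_1\}$, let $K(v)$ be the cluster of $v$ in $Q_{r/4}$.

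Apply Lemma \ref{lem:layer} in $Q_{r/4}$, with $g(x)=\|x\|_\infty-1$ and with marks of density $h_w$. By \eqref{e:mark}, the probability that $K(v)$ meets $\partial Q_{r/4}$ and contains no mark is at most $e^{-\Lambda}$. A set of at most $1/h_w$ vertices is unmarked with probability at least $\frac14$. Therefore
\begin{equation}\label{e:thin}
\P\big(K(v)\cap\partial Q_{r/4}\ne\emptyset,\ |K(v)|\le1/h_w\big)\le4e^{-\Lambda}.
\end{equation}

Next consider \eqref{e:russo} at radius $r/2$. Keep only the pivotal edges that are crossed in direction $e_1$, and translate each of them to $(0,e_1)$. This gives
\[
\chi_{r/2}'\ge\sum_{x\in Q_{r/4}}\sum_y\P\big(x\conn0,\ e_1\conn y,\ 0\nconn e_1,\text{ all in }Q_{r/2}(x)\big).
\]
For $x\in Q_{r/4}$ we have $Q_{r/4}\subseteq Q_{r/2}(x)\subseteq Q_r$. So the right-hand side is at least
\[
\E\big[|K(0)|\,|K(e_1)|;\ 0\nconn e_1\inn Q_r\big].
\]
By Markov's inequality and \eqref{e:thin},
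\[
\alpha_r\le8e^{-\Lambda}+h_w^2\chi_{r/2}'\le8e^{-\Lambda}+(6J/r)^{2d}\,\Lambda\,(2r)^d.
\]
Since $e^{-\Lambda}\le R^{-d}$ for large $n$, the lemma follows.
\end{proof}

\begin{lemma}[Two arms from a pair of vertices]\label{lem:pair}
Let $r\ge2s$ be even, and let $y,y'\in Q_s$. Then
\[
\P(y\conn y'\inn Q_s)\;\P(\mathsf{Two}_r(y,y'))\le2d|Q_s|\,\alpha_{r/2}.
\]
\end{lemma}

\begin{proof}
Condition on the cluster $C$ of $y$ in $Q_r$, and suppose that $C$ meets $\partial Q_r$ and $y'\notin C$. Let $E_1$ be the event that $y'\conn\partial Q_r$ in $Q_r\setminus C$. Let $E_2$ be the event that $y'$ is connected in $Q_s\setminus C$ to a neighbor of $C\cap Q_s$.

Both events are increasing in the edges off $C$, and $E_2$ has conditional probability at least $\P(y\conn y'\inn Q_s)$. By the Harris inequality, the left-hand side in the lemma is at most the probability that $C$ is as above and $E_1\cap E_2$ occurs. In that case $\mathsf{Two}_r(v,v')$ occurs for some neighbors $v,v'\in Q_s$. This implies the corresponding two-arm event in $Q_{r/2}(v)$, which has probability $\alpha_{r/2}$. A union bound over $(v,v')$ completes the proof.
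\end{proof}

\section{Steering a connection}\label{sec:steer}

We now show that a connection which reaches a fresh box also reaches a smaller concentric box. This holds whatever the network looks like elsewhere.

\begin{prop}[Steering]\label{prop:steer}
For each $\eta\in(0,1)$ there is $\kappa\in(0,\frac12]$ such that, for large $n$, condition $\mathsf H(n,\kappa)$ implies the existence of an even integer $b\le R$ with the following properties.
\begin{enumerate}
\item[(S1)] In any network in which $Q_{5b}(u)$ is fresh, and for any vertex set $o$ disjoint from $Q_{5b}(u)$,
\[
\P\big(o\conn Q_{2b}(u),\ o\nconn Q_{3b/2}(u)\big)\le\eta.
\]
\item[(S2)] $\P_p\big(Q_b\conn\{x_1=11b\}\inn Q_{11b}\big)\ge1-\eta$.
\end{enumerate}
\end{prop}

\subsection{The choice of scales}
Define
\begin{gather*}
k_4=C_1+3,\qquad k_0=dk_4+1,\qquad k_3=k_0+2,\\
k_2=k_0+2C_1+C_2+10,\qquad k_1=C_1+4,
\end{gather*}
and let $C_3=k_1+k_2+k_3+k_4+1$. These integers do not depend on $\eta$. Put
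\[
\eta_1=\eta/(2d),\qquad\eta_0=\eta_1^{d2^d},\qquad\kappa=\eta_0/(8C_3).
\]
Consider the radii $r_0=\Lambda^{C_3i}$ for $0\le i<\lfloor n/C_3\rfloor$. The product of the ratios $\pi_{r_0\Lambda^{C_3}}/\pi_{r_0}$ is at least $\pi_R\ge2^{-\kappa n}$. So one of these radii satisfies
\begin{equation}\label{e:flat}
\pi_{r_0\Lambda^{C_3}}\ge2^{-2\kappa C_3}\pi_{r_0}\ge(1-\eta_0/4)\,\pi_{r_0}.
\end{equation}
Fix this $r_0$, and set
\[
s=\Lambda^{k_1}r_0,\qquad r_1=\Lambda^{k_2}s,\qquad w=\Lambda^{k_3}r_1,\qquad b=\Lambda^{k_4}w.
\]
All these radii are powers of two, and $12b\le r_0\Lambda^{C_3}\le R$.

\subsection{Construction of a seed}
An \emph{orthant face} of $Q_b$ is a set of the form
\[
\{x\in Q_b:\ x_i=\varsigma_ib,\ \varsigma_jx_j\ge0\text{ for all }j\ne i\},\qquad 1\le i\le d,\ \varsigma\in\{-1,1\}^d.
\]
The $d2^d$ orthant faces cover $\partial Q_b$, and $\mathfrak S$ permutes them transitively.

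\begin{lemma}[A seed]\label{lem:seed}
Property \textup{(S2)} holds. Moreover, there is a set $Y$ with $0\in Y\subseteq Q_s$ such that
\begin{enumerate}
\item[(i)] $\P(Y\nconn F\inn Q_b)\le\eta_1$ for every orthant face $F$ of $Q_b$;
\item[(ii)] $\P\big(\mathsf{Two}_{r_1}(y,y')\text{ occurs for some }y,y'\in Y\big)\le\Lambda^{-k_0-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:level} and the choice of $k_1$, we have $|A_s|\ge\Lambda^2|Q_{2r_0}|$. So we can greedily choose a set $Y_0\subseteq A_s$ of $\Lambda^2$ points at mutual distances greater than $2r_0$. Let $Y$ consist of $0$ and all the images of $Y_0$ under $\mathfrak S$. Then $Y\subseteq A_s$ and $|Y|\le\Lambda^3$.

Let $N$ count the $y\in Y_0$ with $y\conn\partial Q_{r_0}(y)$, and let $N'\le N$ count those with $y\conn\partial Q_{12b}(y)$. The variable $N$ is binomial, with mean $\mu=\Lambda^2\pi_{r_0}\ge\Lambda$. By \eqref{e:flat}, $\E[N-N']\le\eta_0\mu/4$. The inequalities of Chebyshev and Markov give
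\[
\P(Y\nconn\partial Q_{11b})\le\P(N<\mu/2)+\P(N-N'\ge\mu/2)\le4/\Lambda+\eta_0/2\le\eta_0.
\]
By the Harris inequality and the symmetry of $Y$,
\[
\P(Y\nconn F\inn Q_b)^{d2^d}\le\P(Y\nconn\partial Q_b)\le\eta_0.
\]
This is (i). The same argument with the $2d$ faces of $Q_{11b}$ gives (S2).

Any two points of $Y$ are connected in $Q_s$ with probability at least $t^2$, by the Harris inequality. By Lemmas \ref{lem:edge} and \ref{lem:pair}, the probability in (ii) is at most
\[
|Y|^2\,t^{-2}\cdot2d|Q_s|\,\Lambda^{C_2}(r_1/2)^{-d}\le\Lambda^{2C_1+C_2+9}(s/r_1)^d\le\Lambda^{-k_0-1}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:steer}}
It remains to prove (S1), and we may take $u=0$. Put $\Delta=3wJ+2r_1$, so that $\Delta\le b/(2d)$. For $0\le i\le d$, let
\[
U_i=\big\{x:\ |x_j|\le b+i\Delta\text{ for }j\le i,\quad|x_j|\le2b+i\Delta\text{ for }j>i\big\}.
\]
Then $U_0=Q_{2b}$ and $U_d\subseteq Q_{3b/2}$. It suffices to show that
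\begin{equation}\label{e:step}
\P(o\conn U_{i-1},\ o\nconn U_i)\le2\eta_1\qquad\text{for }1\le i\le d.
\end{equation}

Let $U^+=\{z:\dist(z,U_{i-1})<3wJ\}$. For $z\in U^+$, the box $Q_b(z)$ is contained in $Q_{5b}$. Let $F_z$ be its orthant face in the $i$th direction whose signs are opposite to those of the coordinates of $z$, with ties broken arbitrarily. Every $x\in F_z$ satisfies
\[
|x_i|=\big||z_i|-b\big|,\qquad|x_j|\le\max\{|z_j|,b\}\quad\text{for }j\ne i.
\]
Hence the $2r_1$-neighborhood of $T=\bigcup_{z\in U^+}F_z$ is contained in $U_i$.

Let $Z$ contain each vertex of $U^+$ independently with probability $h_w$. Form a configuration $\omega^Z$ from $\omega$ by adding an open edge between $z$ and $z+y$ for each $z\in Z$ and $y\in Y\setminus\{0\}$. If the event in \eqref{e:step} occurs, then so does one of
\begin{align*}
B_1&=\{o\conn U_{i-1}\text{ and }o\nconn Z\text{ in }\omega\},\\
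B_2&=\{o\conn Z\text{ and }o\nconn T\text{ in }\omega^Z\},\\
B_3&=\{o\conn T\text{ in }\omega^Z,\text{ and }o\nconn U_i\text{ in }\omega\}.
\end{align*}

For $B_1$, apply Lemma \ref{lem:layer} with $g=3wJ-\dist(\cdot,U_{i-1})$ and target $Z$. By \eqref{e:mark}, $\P(B_1)\le e^{-\Lambda}$.

For $B_2$, condition on $Z$. By Lemma \ref{lem:seed}(i), each $z\in Z$ is connected to $F_z\subseteq T$ in $\omega^Z$ with probability at least $1-\eta_1$. Theorem \ref{th:glue} gives $\P(B_2)\le\eta_1$.

For $B_3$, note first that $\E|Z|\le h_w|Q_{5b}|\le\Lambda^{k_0}$. The probability that two points of $Z$ lie within distance $2r_1$ of each other is at most $\Lambda^{k_0}h_w|Q_{2r_1}|\le1/\Lambda$. The probability that the event in Lemma \ref{lem:seed}(ii), translated by $z$, occurs for some $z\in Z$ is also at most $1/\Lambda$. Suppose that neither of these happens.

Let $C$ be the set of vertices connected to $o$ in $\omega$, and suppose that $C$ meets $z+Y$ for some $z\in Z$. Since $o$ lies outside $Q_{r_1}(z)$, some cluster of $Q_{r_1}(z)$ contained in $C$ joins $z+Y$ to $\partial Q_{r_1}(z)$. No other cluster of $Q_{r_1}(z)$ that meets $z+Y$ reaches $\partial Q_{r_1}(z)$. These other clusters are therefore entire clusters of $\omega$, and they meet no set $z'+Y$ with $z'\in Z\setminus\{z\}$.

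It follows that every vertex connected to $o$ in $\omega^Z$ lies within distance $2r_1$ of $C$. So $B_3$ does not occur, and we conclude that $\P(B_3)\le2/\Lambda$.

Adding the three bounds proves \eqref{e:step} for large $n$.\qed

\section{Renormalization: proof of Theorem \ref{th:main}}\label{sec:renorm}

Fix $\delta\in(0,\frac19)$ so small that site percolation on $\Z^2$ with parameter $1-9\delta$ has the following two properties, which hold by the Peierls argument.
\begin{itemize}
\item The origin is adjacent to an infinite open path with probability at least $\frac12$.
\item For every $m\ge1$, an open path crosses $[1,m+2]\times[1,m]$ from left to right with probability at least $1-e^{-m}$.
\end{itemize}
Fix $k\ge1$ with $(1-\delta)^k\le\delta$. We apply Proposition \ref{prop:steer} with a value $\eta\le\delta$, chosen below in terms of $d$, $k$ and $\delta$ only. Put $M=100kb$.

\subsection{The exploration}
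View $\Z^2$ as the span of the first two coordinates of $\Z^d$. The cubes $D_x=Q_M((2M+1)x)$, for $x\in\Z^2$, tile $\Sl_M$. For neighbors $x,y\in\Z^2$, the \emph{axis} is the line through the centers of $D_x$ and $D_y$. For $0\le j\le k+1$, define the \emph{stub} and its \emph{end} by
\begin{align*}
S^j_{xy}&=\{v\in D_y:\ \dist(v,\text{axis})\le11b,\ \dist(v,D_x)\le10bj\},\\
F^j_{xy}&=\{v\in S^j_{xy}:\ \dist(v,D_x)=10bj\}.
\end{align*}
In particular $S^0_{xy}=\emptyset$. Stubs that enter the same cube through different faces are far apart.

Let $\Vcal\subseteq\Z^2$, let $I\subseteq\Vcal$ be finite, and let $o=\bigcup_{x\in I}D_x$. We grow a finite vertex set $W$, starting from $W=o$. At each moment, exactly the edges with both ends in $W$ have been revealed. The sites of $I$ count as examined and good.

We say that an unexamined site $y$ is \emph{primed by} its neighbor $x$ if, for some $0\le j<k$,
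\begin{equation}\label{e:primed}
W\cap S^{k+1}_{xy}=S^j_{xy}\qquad\text{and}\qquad\P\big(o\conn F^{j+1}_{xy}\inn W\cup S^{j+1}_{xy}\ \big|\ \text{revealed edges}\big)\ge1-\delta.
\end{equation}
Every unrevealed edge involved in this event has an endpoint in $S_{xy}^{j+1}\setminus S^j_{xy}$. So \eqref{e:primed} remains true when vertices outside $S^{k+1}_{xy}$ are added to $W$.

At the start, each $x\in I$ primes all its unexamined neighbors with $j=0$. To see this, apply (S2) to a copy of $Q_b$ inside $D_x$ that is centered on the axis and touches the face towards $y$.

At each step we take an unexamined site $x\in\Vcal$ with a good neighbor, in breadth-first order, and examine it as follows.
\begin{enumerate}
\item Add $D_x$ to $W$.
\item Treat the unexamined neighbors $y\in\Vcal$ of $x$ in turn. Add $S^1_{xy},S^2_{xy},\dots$ to $W$ one at a time, stopping as soon as $x$ primes $y$ or $S^k_{xy}$ has been added. If $x$ primes $y$ at the outset, add nothing.
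\item Declare $x$ \emph{good} if $o\conn D_x$ in $W$ and $x$ primes all these neighbors.
\end{enumerate}
Thus each site is primed by a good neighbor at the time when it is examined.

\begin{lemma}[Most sites are good]\label{lem:good}
If $\eta$ is small enough in terms of $d$, $k$ and $\delta$, then each examined site is good with conditional probability at least $1-9\delta$, given the past.
\end{lemma}

\begin{proof}
Condition on the past, and let $W_0$ be the current value of $W$. Let $x$ be primed by $x'$ with index $j$, and write $F=F^{j+1}_{x'x}$. With probability at least $1-\delta$ we have $o\conn F$ in $W_0\cup D_x$.

Fix an unexamined neighbor $y\in\Vcal$ of $x$. Consider the network on $W_0\cup D_x\cup S^{k+1}_{xy}$, in which the revealed edges have probability $0$ or $1$. Let $u_*\in S^{k+1}_{xy}$ be the point on the axis at distance $10bk+5b$ from $D_x$.

Cover $F$ by at most $6^d$ boxes $Q_{2b}(u)$ with $u\in F$. From each such $u$, walk within $F$ to the axis of $x'$ and $x$, then along this axis to the center of $D_x$, and then along the axis of $x$ and $y$ to $u_*$. This takes at most $500k$ steps of length at most $b/2$.

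For each point $v$ of these walks, $Q_{5b}(v)$ lies in $D_x\cup S_{xy}^{k+1}$ and is disjoint from $W_0$. Indeed, $W_0\cap D_x$ consists of $S^j_{x'x}$, which is at distance at least $10b$ from $F$, and of stubs coming from the other examined neighbors of $x$. So all the boxes $Q_{5b}(v)$ are fresh and disjoint from $o$.

For consecutive points $v,v'$ we have $Q_{3b/2}(v)\subseteq Q_{2b}(v')$. By (S1) and a union bound,
\begin{equation}\label{e:far}
\P\big(o\conn F,\ o\nconn Q_{2b}(u_*)\big)\le6^d\cdot500k\,\eta=\delta
\end{equation}
in this network, where we have now chosen $\eta=\delta/(6^d\cdot500k)$. If $o\conn Q_{2b}(u_*)$ in this network, then $o\conn F^k_{xy}$ in $W_0\cup D_x\cup S^k_{xy}$.

Let $W_1\supseteq W_0\cup D_x$ be the value of $W$ when the treatment of $y$ begins. For $1\le i\le k$, let $G_i$ be the event that $S^i_{xy}$ gets added and that $o\conn F^i_{xy}$ in $W_1\cup S^i_{xy}$. Then $G_{i+1}\subseteq G_i$. The stub $S^i_{xy}$ is added only when \eqref{e:primed} fails with index $i-1$. So $G_i$ has conditional probability at most $1-\delta$ just before that stub is added, and $\P(G_k)\le(1-\delta)^k\le\delta$.

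If $o\conn Q_{2b}(u_*)$ and $x$ fails to prime $y$, then $G_k$ occurs. Combining this with \eqref{e:far} and summing over the at most four choices of $y$, we see that $x$ fails to be good with probability at most $\delta+4\cdot2\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
By Lemma \ref{lem:good}, we can couple the exploration, one site at a time, with site percolation of parameter $1-9\delta$ so that every examined site that is open is good. Then every site joined to a neighbor of $I$ by an open path in $\Vcal$ is good. Each good site $x$ satisfies $o\conn D_x$ in $\bigcup_{z\in\Vcal}D_z$.

Part (a) follows by taking $I=\{0\}$ and $\Vcal=\Z^2$.

For (b), take $I=\{0\}\times[1,m]$ and $\Vcal=[0,m+2]\times[1,m]$. With probability at least $1-e^{-m}$, an open path inside the cubes of $\Vcal$ joins the first column of cubes to the last. Translate these cubes so that the first column lies in $\{x_1<-N\}$, the last lies in $\{x_1>N\}$, and all other coordinates lie in $[-N,N]$. The path then contains a crossing of $Q_N$. There is room for $m^{d-2}$ disjoint translates of this kind, and they are independent.\qed

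\section{Near-critical and critical estimates: proofs of Theorems \ref{th:length}--\ref{th:crit}}\label{sec:end}

Let $\kappa$ be as in Theorem \ref{th:main}. For small $\eps>0$, put $\eps'=\eps/3$ and $n=\lceil\kappa^{-1}\log_2(1/\eps')\rceil$. Then
\[
1/\eps'\le\Lambda^\kappa,\qquad R\le\exp\big(C\log^2(1/\eps)\big).
\]

\begin{lemma}[A parameter with few pivotal edges]\label{lem:param}
Let $\eps$ be small and $0<p\le p_c$. If $\varphi_p(S)\ge\frac12$ whenever $0\in S\subseteq Q_R$, then some $q\in[p+\eps',p+2\eps']$ satisfies $\mathsf H(n,\kappa)$.
\end{lemma}

\begin{proof}
Since $\varphi_q(S)$ increases with $q$, Theorem \ref{th:dct} gives $\pi_R'\ge2(1-\pi_R)$ on $[p,1)$. Hence $\pi_R(q)\ge1-e^{-2\eps'}\ge\Lambda^{-\kappa}$ for all $q\ge p+\eps'$. Also, since $1\le\chi_r\le|Q_R|$,
\[
\int_{p+\eps'}^{p+2\eps'}\sum_{j=0}^{n^2}\frac{\chi'_{2^j}(q)}{\chi_{2^j}(q)}\,\mathrm dq\le(n^2+1)\log|Q_R|\le Cn^4.
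\]
So for some $q$ in this interval the sum is at most $Cn^4/\eps'\le\Lambda$. All its terms are nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:length}]
(a) Let $p=p_c-\eps$. If the hypothesis of Lemma \ref{lem:param} held, then Theorem \ref{th:main}(a) would give an infinite cluster at some $q<p_c$. So $\varphi_p(S)<\frac12$ for some $S$ with $0\in S\subseteq Q_R$. By Theorem \ref{th:dct}, $\pi_r(p)\le2\cdot2^{-r/(R+1)}$ for all $r$. Summing over the sets $\partial Q_r$ gives $\E_p|\Ccal(0)|\le CR^d$.

(b) By Theorem \ref{th:dct}, Lemma \ref{lem:param} applies at $p_c$. So the conclusions of Theorem \ref{th:main} hold at some $q\le p_c+2\eps'$, with $M\le CR$. Some vertex of $Q_M$ is then connected to infinity in $\Sl_M$ with probability at least $\beta=1/(2|Q_M|)$. By translation and monotonicity, for $p=p_c+\eps$,
\begin{equation}\label{e:slab}
\P_p(0\conn\infty\inn\Sl_{2M})\ge\beta.
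\end{equation}

(c) Apply Lemma \ref{lem:layer} in $Q_N$, with $g(x)=x_d$, $w=2M$ and $T=\partial Q_N$. Since $d\ge3$, each layer contains the intersection of $Q_N$ with the translate of $\Sl_{2M}$ by any of the relevant vertices $a$. So \eqref{e:slab} verifies the hypothesis of the lemma. Letting $N\to\infty$ and summing over the $2d$ directions, we obtain
\[
\P_p(0\conn\partial Q_r,\ |\Ccal(0)|<\infty)\le2d(1-\beta)^{\lfloor r/6M\rfloor}\le4d\,e^{-\beta r/6M}.
\]

In all three parts, the scales that appear are at most a fixed power of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:walk}]
Let $q$ and $M$ be as in the previous proof, and let $p=p_c+\eps\ge q+\eps'$. The sprinkling inequality \cite[Theorem 2.45]{Gri}, combined with Menger's theorem, states that for every integer $j\ge0$,
\[
\P_p(Q_N\text{ has at most $j$ edge-disjoint crossings})\le\Big(\frac p{p-q}\Big)^j\,\P_q(Q_N\text{ has no crossing}).
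\]
Take $j=\lfloor m^{d-1}/(2\log(1/\eps'))\rfloor$. By Theorem \ref{th:main}(b), the right-hand side tends to $0$ as $N\to\infty$.

Suppose that there are $j$ edge-disjoint crossings, of lengths $L_1,\dots,L_j$. A function $v$ as in \eqref{e:cond} changes by $2N$ along each of them, and $\sum_iL_i\le d|Q_N|$. By the Cauchy--Schwarz inequality, used twice, its energy is at least
\[
\sum_{i=1}^j\frac{(2N)^2}{L_i}\ge\frac{(2N)^2j^2}{d|Q_N|}.
\]
Hence $\mathsf a(p)\ge cM^{2-2d}/\log^2(1/\eps')$. Finally, $\sigma^2(p)=2\mathsf a(p)/\theta(p)\ge\mathsf a(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
The first inequality is the series law for resistances. For the second, let $n$ now be the largest integer for which $R^{4d}\le N$, and work at $p_c$. By Russo's formula, $\E_{\Q_r}[\Npiv(0,x)]=p_c\chi_r'/\chi_r$. Suppose, for a contradiction, that this is at most $\Lambda^{\kappa/2}$ for all $r\le R^{4d}$. Then $\chi_r'<\Lambda\chi_r$ for these $r$.

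There are $2dn^2$ powers of two $\rho$ in $[R^{2d},R^{4d})$, and the product of the ratios $\chi_{2\rho}/\chi_\rho$ is at most $|Q_{R^{4d}}|\le R^{5d^2}$. So one of them satisfies $\chi_{2\rho}\le8^d\chi_\rho$. By Lemma \ref{lem:moment} and the Paley--Zygmund inequality,
\[
\P(|K_\rho|\ge\chi_\rho/2)\ge c\Lambda^{-\kappa/2}>\Lambda^{-\kappa}.
\]
Summing the inequalities $\varphi_{p_c}(Q_i)\ge1$ over $1\le i\le\rho$ gives $\chi_\rho\ge\rho/d$. So $\chi_\rho/2>|Q_R|$, and therefore $\pi_R>\Lambda^{-\kappa}$.

Thus $\mathsf H(n,\kappa)$ holds at $p_c$ with strict inequalities. It consists of finitely many inequalities between polynomials in $p$, so it also holds at some $p<p_c$. This contradicts Theorem \ref{th:main}(a). Since $\Lambda^{\kappa/2}\ge\exp(c\sqrt{\log N})$, the proof is complete.
\end{proof}

\appendix
\section{Proof of Theorem \ref{th:glue}}\label{app}

The proof uses the alternating resampling of clusters introduced by van den Berg, H\"aggstr\"om and Kahn \cite{BHK}.

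\subsubsection*{Reductions}
The inequality is trivial if $T$ is empty or if $o$ meets $A\cup T$. Otherwise we discard $A\cap T$, and contract each of $o$ and $T$ to a single vertex. This leaves the event on the left unchanged and does not increase the right-hand side. By continuity we may assume that all edge probabilities lie in $(0,1)$. Name the vertices so that $T=\{1\}$ and $A=\{2,\dots,m\}$, and write $[k]=\{1,\dots,k\}$.

\subsubsection*{The weights}
Let $C_y$ be the vertex set of the cluster of $y$, and let $E_k=\{k\nconn[k-1]\}$. For a function $F$ of vertex sets, define functions of a vertex $y$ by
\[
H_k^F(y)=\E\big[F(C_k)\1_{\{y\in C_k\}}\mid E_k\big],\qquad H_k(y)=\P(y\in C_k\mid E_k).
\]
Both vanish on $[k-1]$, and $H_k(k)=1$. For $k=m,m-1,\dots,0$, define linear functionals and numbers recursively by
\[
\Phi_k(f)=f(o)-\sum_{j=k+1}^m\lambda_jf(j),\qquad\lambda_k=\Phi_k(H_k)\quad(k\ge1).
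\]
Then $\Phi_0(H_k)=0$ for every $k\in[m]$. Put
\[
c_k^F(y)=\Cov\big(F(C_k),\1_{\{y\in C_k\}}\mid E_k\big).
\]
We claim that
\begin{equation}\label{e:claim}
\Phi_k(c_k^F)\ge0
\end{equation}
for every function $F$ that is increasing on the sets that contain $k$ and avoid $[k-1]$.

\subsubsection*{Proof of the theorem subject to \eqref{e:claim}}
Take $F(C)=\1_{\{C\ne\{k\}\}}$. For $y\ne k$ we have $c_k^F(y)=\P(C_k=\{k\}\mid E_k)H_k(y)$. So \eqref{e:claim} gives $\lambda_k\ge0$.

Splitting according to the smallest element of $C_y\cap[m]$, we get
\[
\P(y\conn[m])=\sum_{k\ge1}\P(E_k)H_k(y),\qquad\P(y\conn A,\ y\nconn1)=\sum_{k\ge2}\P(E_k)H_k(y).
\]
The functional $\Phi_0$ vanishes on both functions. For the first, this says that $\sum_k\lambda_k=\P(o\conn[m])\le1$. For the second, it says that $\P(o\conn A,\ o\nconn1)=\sum_{a\in A}\lambda_a\P(a\nconn1)$. The theorem follows.

\subsubsection*{Proof of \eqref{e:claim}}
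We use downward induction on $k$, and assume \eqref{e:claim} for all $j>k$. Let $G\ge0$ be increasing, and put $f_G(y)=\E[G(C_y);\ y\nconn[k]]$. Then
\[
f_G(y)=\sum_{j>k}\P(E_j)H_j^G(y)+\E[G(C_y);\ y\nconn[m]].
\]
Since $H_j^G$ vanishes on $[j-1]$, we have $\Phi_k(H_j^G)=\Phi_{j-1}(H_j^G)=\Phi_j(c_j^G)\ge0$ for $j>k$. The last term in the display is nonnegative and vanishes on $[m]$. Hence
\begin{equation}\label{e:cone}
\Phi_k(f_G)\ge0.
\end{equation}
It remains to write $c_k^F$ as a sum of functions of this type.

For a vertex set $W$, let $C_k^W$ be the cluster of $k$ after $W$ is deleted, and let $D^W$ be the union of the clusters of $1,\dots,k-1$ after $W$ is deleted. Write $D=D^\emptyset$, so that $E_k=\{k\notin D\}$. For $W\supseteq[k-1]$ with $k\notin W$, put $\mu(W)=\E F(C_k^W)$. On $E_k$ we have $\E[F(C_k)\mid D]=\mu(D)$. Therefore
\begin{equation}\label{e:split}
c_k^F(y)=\E\big[(F(C_k)-\mu(D))\1_{\{y\in C_k\}}\mid E_k\big]+c_k^{\Theta F}(y),
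\end{equation}
where $\Theta F(C)=\E\mu(D^C)$ is the conditional expectation of $\mu(D)$ given $C_k=C$. The function $\Theta F$ is increasing, because $D^C$ decreases with $C$ and $\mu$ is decreasing.

Consider the first term in \eqref{e:split}. The difference $F(C_k)-\mu(D)$ has mean zero given $D$, and the event $\{y\in D\}$ is determined by $D$. So this term equals
\[
\P(E_k)^{-1}\,\E\big[\mu(D)-F(C_k);\ k\notin D,\ y\nconn[k]\big].
\]
Conditioning on $C_y$ shows that this is $f_G(y)/\P(E_k)$, where, for $C$ disjoint from $[k]$,
\[
G(C)=\E\big[\mu(D^C)-F(C_k^C);\ k\notin D^C\big]=\E\big[F(C_k^{D^C})-F(C_k^C);\ k\notin D^C\big].
\]
The second equality holds because the event $\{D^C=W\}$ depends only on edges that touch $W$.

If $k\notin D^C$, then $C_k^C$ avoids $D^C$, so $C_k^C\subseteq C_k^{D^C}$ and the last integrand is nonnegative. When $C$ grows, both $D^C$ and $C_k^C$ shrink, so this integrand grows, configuration by configuration. Thus $G$ is nonnegative and increasing. We extend it to all sets by $G(C)=G(C\setminus[k])$.

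Now \eqref{e:cone} and \eqref{e:split} give $\Phi_k(c_k^F)\ge\Phi_k(c_k^{\Theta F})$, and by iteration $\Phi_k(c_k^F)\ge\Phi_k(c_k^{\Theta^iF})$ for all $i$. The operator $\Theta$ is the transition operator of a finite Markov chain that jumps to $\{k\}$ with positive probability from every state. So $\Theta^iF$ converges to a constant, and $c_k^{\Theta^iF}\to0$. This proves \eqref{e:claim}.\qed

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and D.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.}, 108:489--526, (1987).

\bibitem{BHK} J.~van den Berg, O.~H\"aggstr\"om, and J.~Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms}, 29:417--435, (2006).

\bibitem{BB} N.~Berger and M.~Biskup. Quenched invariance principle for simple random walk on percolation clusters. \emph{Probab. Theory Related Fields}, 137:83--120, (2007).

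\bibitem{BRH} A.~Blanc-Renaudie and T.~Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387, (2026).

\bibitem{CCF} M.~Cabezas, D.~A.~Croydon, and A.~Fribergh. Scaling limits of random walks on critical percolation clusters. arXiv:2612.14042, (2026).

\bibitem{Cerf} R.~Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.}, 43:2458--2480, (2015).

\bibitem{CC} J.~T.~Chayes and L.~Chayes. Bulk transport properties and exponent inequalities for random resistor and flow networks. \emph{Comm. Math. Phys.}, 105:133--152, (1986).

\bibitem{CCN} J.~T.~Chayes, L.~Chayes, and C.~M.~Newman. Bernoulli percolation above threshold: an invasion percolation analysis. \emph{Ann. Probab.}, 15:1272--1287, (1987).

\bibitem{CMT} D.~Contreras, S.~Martineau, and V.~Tassion. Supercritical percolation on graphs of polynomial growth. \emph{Duke Math. J.}, 173, (2024).

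\bibitem{DMMY} I.~Dankovi\'c, M.~Markering, J.~Miller, and Y.~Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. arXiv:2604.14122, (2026).

\bibitem{DERST} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov, and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257, (2026).

\bibitem{DKT} H.~Duminil-Copin, G.~Kozma, and V.~Tassion. Upper bounds on the percolation correlation length. In \emph{In and Out of Equilibrium 3}, Progr. Probab. 77, Birkh\"auser, (2021).

\bibitem{DCT} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation on $\Z^d$. \emph{Enseign. Math.}, 62:199--206, (2016).

\bibitem{dG} P.-G.~de Gennes. La percolation: un concept unificateur. \emph{La Recherche}, 7:919--927, (1976).

\bibitem{Gri} G.~Grimmett. \emph{Percolation}. Springer, Berlin, 2nd edition, (1999).

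\bibitem{GM} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A}, 430:439--457, (1990).

\bibitem{GHL} C.~Gu, T.~Hutchcroft, and X.~Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115, (2026).

\bibitem{HHH} M.~Heydenreich, R.~van der Hofstad, and T.~Hulshof. Random walk on the high-dimensional IIC. \emph{Comm. Math. Phys.}, 329:57--115, (2014).

\bibitem{Kes} H.~Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.}, 109:109--156, (1987).

\bibitem{KN} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.}, 178:635--654, (2009).

\bibitem{KNi} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397, (2024).

\bibitem{MP} P.~Mathieu and A.~Piatnitski. Quenched invariance principles for random walks on percolation clusters. \emph{Proc. R. Soc. A}, 463:2287--2307, (2007).

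\bibitem{OAI} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, \texttt{github.com/openai/math}, (2026).

\bibitem{Pet} G.~Petridis. New proofs of Pl\"unnecke-type estimates for product sets in groups. \emph{Combinatorica}, 32:721--733, (2012).

\end{thebibliography}

\end{document}
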